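# Global existence and collisional modified scattering for the Vlasov–Poisson–Landau system near vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global classical solutions of finite mass to the Vlasov–Poisson–Landau system in $\mathbb R^3$, with Coulomb collisions and one or two species. The data are small multiples of any profile in an open and dense subset of a weighted cone of nonnegative functions. No symmetry, neutrality or closeness to a Maxwellian is assumed.

We also determine their large time behavior. Along logarithmic corrections of the free characteristics, each species converges to a function which is Gaussian in the position variable. In contrast with collisionless plasmas, the correction is the same for both signs of the charge. It is the asymptotic electric field multiplied by the mean charge of the particles having the given velocity. The proof subtracts the solution of the *asymptotic Landau equations* and controls the remainder by an energy estimate which is uniform in the accumulated number of collisions.

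## 1. Introduction

We study a plasma of small total mass which expands into vacuum under its own electric field and Coulomb collisions. It is governed by the Vlasov–Poisson–Landau system
$$\partial_tf_i+v\cdot\nabla_xf_i+q_iE\cdot\nabla_vf_i=Q(\bar f,f_i),\qquad E=\nabla\Delta^{-1}\sum_{i\in I}q_i\int_{\mathbb R^3} f_i\,dv,\tag{1.1}$$
where

- $I=\{+\}$ or $I=\{+,-\}$ labels the species, which have mass $1$ and charges $q_\pm=\pm1$;
- $f_i:\mathbb R_+\times\mathbb R^3_x\times\mathbb R^3_v\to\mathbb R_+$ is the distribution of species $i$, and $\bar f=\sum_if_i$;
- $\nabla\Delta^{-1}$ is the convolution with $x/(4\pi|x|^3)$;
- $Q$ is the Landau operator in the variable $v$. With $\mathsf a(v)=|v|^{-3}(|v|^2\mathrm{Id}-v\otimes v)$ and $A[p]=\mathsf a*p$,
$$Q(p,h)=\nabla\cdot\big(A[p]\nabla h-h\,\nabla\cdot A[p]\big)=A[p]:\nabla^2h+8\pi ph.\tag{1.2}$$

**1.1. Well-posedness for the Vlasov–Poisson–Landau system.** Global solutions close to a spatially uniform Maxwellian were constructed by Guo [16] on the torus, and by Strain–Zhu [25] and Duan–Yang–Zhao [10] in the whole space. Chaturvedi–Luk–Nguyen [8] treated the weakly collisional regime, and Flynn [11] the local theory. These global results do not apply to finite mass in $\mathbb R^3$. The near-vacuum problem for (1.1) is recorded as open in [20].

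**1.2. Stability of vacuum for collisional equations.** Vacuum is stable for the cutoff Boltzmann equation [18] and for the Vlasov–Poisson–Boltzmann system with suitable soft potentials [14]. For the Landau equation without a field and with a kernel of degree $\gamma+2$, stability was proved by Luk [23] for $-2<\gamma<0$ and by Chaturvedi [6] for $0\le\gamma\le1$. Along the free flow, the collision term has size $t^{-3-\gamma}$, which is integrable in these cases. For the Coulomb kernel, $\gamma=-3$, it does not decay at all.

Still without a field, Chaturvedi–Luk [7] studied the linear stability of traveling Maxwellians for very soft potentials. Thermalization near vacuum for very soft and Coulomb potentials is the subject of a recent preprint of X. Li [21]. We have not been able to compare its hypotheses with ours, and we claim no priority for the equation without a field.

**1.3. Modified scattering and asymptotic equations.** Without collisions, small solutions are global and $E$ decays as $t^{-2}$ [1]. Each $f_i$ converges along the curves
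$$t\mapsto\big(x+tv-q_i\log(t)E^\infty(v),\,v\big),\tag{1.3}$$
where $E^\infty$ is the self-similar profile of the field [9, 19, 24, 12]. Opposite charges therefore drift apart.

For the Vlasov–Maxwell system, Bigorgne [2] isolates the self-similar leading part of the dynamics as a separate system, the asymptotic Maxwell equations. He subtracts its solution and estimates the remainder in coordinates which follow the corrected characteristics, with a hierarchy of weights. We carry this strategy over to (1.1). Here the asymptotic system is nonlinear and irreversible, and it changes the correction (1.3).

**1.4. General notations.** We write $\langle z\rangle=(1+|z|^2)^{1/2}$. The norms of $C^m$ are supremum norms. For functions on $\mathbb R^3$,
$$\|h\|_{L^2_l}=\|\langle z\rangle^lh\|_{L^2},\qquad\|h\|_{H^1_l}=\|h\|_{L^2_l}+\|\nabla h\|_{L^2_l},\qquad\|h\|_*=\sup\langle z\rangle^6|h|.$$
For $\mathbb R^I$-valued functions we set $\bar h=\sum_ih_i$ and $Q(h,h')_i=Q(\bar h,h'_i)$. Finally, $f^\sharp(t,x,v)=f(t,x+tv,v)$.

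We fix a smooth weight $0<\kappa(v)\le\langle v\rangle^{-4}$ such that $\nabla\log\kappa$ and all its derivatives are bounded. Examples are $\langle v\rangle^{-l}$ with $l\ge4$, and small multiples of $e^{-a\langle v\rangle}$.

**Definition 1.1.** Let $\mathcal P$ be the Fréchet space of smooth $F:\mathbb R^3_x\times\mathbb R^3_v\to\mathbb R^I$ such that $\sup e^{\lambda|x|}|\partial^\alpha F|<\infty$ for all $\lambda$ and $\alpha$. A profile $F\in\mathcal P$ is *nondegenerate* if, for each $i$,
$$F_i\ge0,\qquad\inf_v\int F_i(x,v)\,dx>0.$$
A smooth solution $f\ge0$ of (1.1) is *regular* if $f^\sharp(t)/\kappa$ is bounded in $\mathcal P$ on compact time intervals.

Nondegenerate profiles form an open and dense subset of the nonnegative cone of $\mathcal P$.

**1.5. Statement of the main result.**

**Theorem 1.2.** *Let $F$ be a nondegenerate profile. There is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$, the data $f(0,x,v)=\epsilon\kappa(v)F(x,v)$ give rise to a unique regular solution of (1.1) on $\mathbb R_+$.*

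*Moreover, there are functions $\varrho_i^\infty,u^\infty,\theta^\infty$, bounded in $C^1(\mathbb R^3)$, with $\varrho_i^\infty$ and $\theta^\infty$ bounded below by a positive constant, for which the following holds. Set*
$$f_i^\infty(x,v)=\frac{\epsilon\kappa(v)\varrho_i^\infty(v)}{(2\pi\theta^\infty(v))^{3/2}}\exp\Big(-\frac{|x-u^\infty(v)|^2}{2\theta^\infty(v)}\Big),$$
$$E^\infty=\nabla\Delta^{-1}\Big(\epsilon\kappa\sum_iq_i\varrho_i^\infty\Big),\qquad\chi^\infty=\frac{\sum_iq_i\varrho_i^\infty}{\sum_i\varrho_i^\infty}.$$

1. *For $t\ge2$ and $y\in\mathbb R^3$,*
$$\Big|\frac{t^3}{\kappa(y)}\int f_i(t,ty,v)\,dv-\epsilon\varrho_i^\infty(y)\Big|+\langle y\rangle^2\big|t^2E(t,ty)-E^\infty(y)\big|\lesssim\epsilon\frac{\log^2t}{t}.$$
2. *For $t\ge2$,*
$$\sup_{x,v}\Big|f_i\big(t,x+tv-\log(t)\chi^\infty(v)E^\infty(v),v\big)-f_i^\infty(x,v)\Big|\lesssim\epsilon(1+\epsilon t)^{-1/32}.$$
*This difference also tends to $0$ in $L^1_{x,v}$.*
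3. *As $\epsilon\to0$, uniformly in $v$, $\varrho_i^\infty(v)$ tends to $\int F_i(x,v)\,dx$, and $u^\infty(v)$ and $\theta^\infty(v)$ tend to the mean and the temperature of $x\mapsto\bar F(x,v)$.*

*The constants depend only on $\kappa$ and $F$.*

**Corollary 1.3.** *The function $f^\sharp(t)$ converges in $L^1_{x,v}$ if and only if $\chi^\infty\equiv0$.*

**Remark 1.4.** Both species follow the same corrected characteristics. Collisions replace the charge $q_i$ in (1.3) by the mean charge $\chi^\infty(v)$.

**Remark 1.5.** The dynamics is not a small perturbation of the collisionless one. By the third statement, $\epsilon^{-1}\|f^\infty-f(0)\|_{L^1}$ has a positive limit as $\epsilon\to0$, unless every $F(\cdot,v)$ is already a Maxwellian.

**Remark 1.6.** The sign of the field plays no role in the proof, which also covers the gravitational case. The exponent $1/32$ is not optimized.

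**1.6. Related open problems.**

1. The threshold $\epsilon_0$ depends on the lower bound in Definition 1.1, so we do not obtain a whole ball around vacuum. Data with Gaussian decay or compact support in $v$ are not covered.
2. Species of different masses would require a corresponding version of Proposition 4.1.

**1.7. Structure of the paper.** Section 2 collects preliminary facts, introduces the coordinates and describes the argument. Section 3 contains weighted estimates for $Q$. We solve the asymptotic Landau equations in Section 4. The bootstrap argument is set up in Section 5, and its error terms are estimated in Section 6. Section 7 concludes the proof. Local existence is proved in the appendix.

## 2. Preliminaries

**2.1. Local solutions.** Besides (1.1), we will use the *asymptotic Landau equations*
$$\partial_\tau G=Q(G,G),\qquad G(0,y,z)=F(z,y),\tag{2.1}$$
where $Q$ acts on $z$ and $y\in\mathbb R^3$ is a parameter.

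**Proposition 2.1.** *Let $0\le F\in\mathcal P$.*

1. *The data $\epsilon\kappa F$ give rise to a unique maximal regular solution of (1.1). It extends beyond any finite time up to which $A[\bar f]$, $E$ and $\bar f$ remain bounded in $C^2_{x,v}$.*
2. *Given $T$, if $\epsilon$ is small enough, the solution exists on $[0,T]$, and $f^\sharp(t)/(\epsilon\kappa)=F+O_T(\epsilon)$ in $\mathcal P$ on this interval.*
3. *Problem (2.1) has a unique maximal nonnegative solution which is bounded in $\mathcal P$, as a function of $(z,y)$, on compact time intervals. It extends beyond any finite time up to which $A[\bar G]$ and $\bar G$ remain bounded in $C^2_z$, uniformly in $y$.*

**2.2. The collision operator.** In Sections 2.2, 2.3 and 3, the functions $p,h,h',h'',g,\varphi$ are smooth and decay, with all their derivatives, faster than any exponential. We view matrices as bilinear forms and set
$$|\xi|_A^2=\langle z\rangle^{-3}\big(|\xi|^2+|z\wedge\xi|^2\big)\le|\xi|^2.$$

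**Lemma 2.2.** *For a scalar function $p$,*
$$|A[p](\xi,\xi')|\lesssim\|p\|_{L^2_4}|\xi|_A|\xi'|_A.\tag{2.2}$$
*If $p\ge0$, $\int p\ge1/C_0$ and $\|p\|_*\le C_0$, then*
$$A[p](\xi,\xi)\gtrsim_{C_0}|\xi|_A^2.\tag{2.3}$$
*For any Schwartz function $N$,*
$$\int Q(p,N\varphi)\varphi=-\int NA[p](\nabla\varphi,\nabla\varphi)+\frac12\int Q(p,N)\varphi^2.\tag{2.4}$$

*Proof.* We have $A[p](\xi,\xi)=\int|z-z'|^{-3}|(z-z')\wedge\xi|^2p(z')\,dz'$. The region $|z-z'|\ge\langle z\rangle/2$ contributes at most $C|\xi|_A^2\int\langle z'\rangle^2|p|$. On its complement $\langle z'\rangle\ge\langle z\rangle/2$, and the Cauchy–Schwarz inequality gives the bound $C\langle z\rangle^{-7/2}|\xi|^2\|p\|_{L^2_4}$. Applied to the positive and negative parts of $p$, this proves (2.2).

For (2.3), choose a ball $\mathcal B$, depending only on $C_0$, which carries half of the mass of $p$. Since $p$ is bounded, it cannot concentrate near the line $z+\mathbb R\xi$. Hence $\int_{\mathcal B}|(z-z')\wedge\xi|^2p(z')\,dz'\gtrsim|\xi|^2$. By the triangle inequality, this integral then also controls $|z\wedge\xi|^2$. Finally, $|z-z'|\lesssim\langle z\rangle$ on $\mathcal B$.

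Identity (2.4) follows from the divergence form in (1.2) and two integrations by parts. $\square$

**2.3. Maxwellians and the linearised operator.** The conserved moments of $h:\mathbb R^3\to\mathbb R^I$ are
$$\Pi h=\Big(\Big(\int h_i\Big)_{i\in I},\ \int z\bar h,\ \int|z|^2\bar h\Big).$$
We have $\Pi Q(h,h)=0$. Moreover, $\Pi h=0$ implies $\Pi\partial_zh=0$.

The moment vectors $U$ with positive masses $\varrho_i$ and positive temperature $\theta$ form an open convex set. For such a $U$, with mean $u$, let
$$\varrho=\sum_i\varrho_i,\qquad c_i=\frac{\varrho_i}\varrho,\qquad M=\frac{\varrho\,e^{-|z-u|^2/(2\theta)}}{(2\pi\theta)^{3/2}},\qquad\mathbf M=\mathbf M_U=(c_iM)_{i\in I}.$$
Then $\Pi\mathbf M_U=U$ and $Q(\mathbf M,\mathbf M)=0$. The differential of $U\mapsto\mathbf M_U$ has the form $d\mathbf M[X]=(c_iM\psi_i)_i$. Here $\psi_i=a_i+b\cdot z+b'|z|^2$ is a *collision invariant* depending linearly on $X$.

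Let $U_0(y)=\Pi F(\cdot,y)$ and $\mathbf M_0=\mathbf M_{U_0}$. As $F$ is bounded and nondegenerate, the masses and the temperature of $U_0$ are bounded below. We fix a compact convex set $\mathcal U$ of admissible moment vectors whose interior contains the closure of the range of $U_0$. All estimates below are uniform in $U\in\mathcal U$.

Set $\|\varphi\|_M^2=\int M(|\nabla\varphi|_A^2+\langle z\rangle^{-1}|\varphi|^2)$, and let $P$ be the $L^2(M\,dz)$-orthogonal projection onto the span of $1,z,|z|^2$. After an affine change of variables, Guo's coercivity estimate [15, Lemma 5 and Corollary 1] reads, for scalar $\varphi$,
$$-\int\big(Q(M,M\varphi)+Q(M\varphi,M)\big)\varphi\gtrsim\|\varphi-P\varphi\|_M^2.\tag{2.5}$$

**Lemma 2.3.** *Let $\varphi$ be $\mathbb R^I$-valued and $\mathbf M\varphi=(c_iM\varphi_i)_i$. Then*
$$\int\big(Q(\mathbf M,\mathbf M\varphi)+Q(\mathbf M\varphi,\mathbf M)\big)\cdot\varphi\le-c\|\varphi\|_M^2+C|\Pi(\mathbf M\varphi)|^2.$$

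*Proof.* Consider first a scalar $\varphi$. The left side of (2.5) equals $\frac12\iint M(z)M(z')\,\mathsf a(z-z')(\xi,\xi)$ with $\xi=\nabla\varphi(z)-\nabla\varphi(z')$. It is thus at most $2\int MA[M](\nabla\varphi,\nabla\varphi)$. By (2.5) and (2.3), the latter integral controls $\int M|\nabla P\varphi|_A^2$. Now $P\varphi$ is determined by its gradient and by $\int MP\varphi=\int M\varphi$, so
$$\|\varphi\|_M^2\lesssim\int MA[M](\nabla\varphi,\nabla\varphi)+\Big|\int M\varphi\Big|^2.\tag{2.6}$$

In the vector case, write $\varphi_i=\varphi^0+\varphi_i'$ with $\varphi^0=\sum_ic_i\varphi_i$. Since $\sum_ic_i\varphi_i'=0$, the quadratic form of the lemma is
$$\int\big(Q(M,M\varphi^0)+Q(M\varphi^0,M)\big)\varphi^0-\sum_ic_i\int MA[M](\nabla\varphi_i',\nabla\varphi_i').$$
We conclude by (2.5) and (2.6), because $\Pi(\mathbf M\varphi)$ controls $P\varphi^0$ and each $\int M\varphi'_i$. $\square$

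**2.4. The system in variables adapted to modified scattering.** Throughout the paper,
$$\delta=\tfrac1{32},\qquad k(y)=\epsilon\kappa(y).$$
Let $T\ge3$ and let $f$ be a regular solution. For $t\ge T$, define
$$\varrho_i(t,y)=\frac{t^3}{k(y)}\int f_i(t,ty,v)\,dv,\qquad\mathbb E(t,y)=t^2E(t,ty)=\nabla\Delta^{-1}\Big(k\sum_iq_i\varrho_i\Big).$$
Let $J_t$ be the convolution in $y$ with a radial mollifier, rescaled to be supported in $\{|y|\le t^{-\delta}\}$. As long as the $\varrho_i$ are bounded below, we can set
$$\chi=\sum_iq_ic_i,\qquad B(t)=-\int_T^tJ_{t'}(\chi\mathbb E)(t')\frac{dt'}{t'},\qquad K_i=q_i\mathbb E-J_t(\chi\mathbb E).$$
We then define $g$ by
$$f(t,x,v)=k(y)\,g(t,y,z),\qquad y=\frac xt,\qquad z=x-tv-B(t,y).\tag{2.7}$$
In particular $\int g_i\,dz=\varrho_i$.

Along the characteristics of species $i$,
$$\dot y=-t^{-2}(z+B),\qquad\dot z=-t^{-1}K_i+t^{-2}(z+B)\cdot\nabla_yB.$$
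As $\mathsf a$ is even and homogeneous of degree $-1$, $Q$ is invariant under the change of variable $v\mapsto z$. Hence (1.1) becomes
$$(Y_i+\mathsf b_0)g_i=k\,Q(g,g)_i,\qquad Y_i=\partial_t+\mathsf b\cdot\nabla_{y,z}-t^{-1}K_i\cdot\nabla_z,\tag{2.8}$$
where
$$\mathsf b=t^{-2}\big(-(z+B),\ (z+B)\cdot\nabla_yB\big),\qquad\mathsf b_0=-t^{-2}(z+B)\cdot\nabla\log\kappa(y).$$
The vector fields $Y_i$ are divergence free. We write $Yg=(Y_ig_i)_i$. From now on, $\partial^\alpha$ denotes derivatives in $(y,z)$.

**2.5. Key elements of the proof.** Dropping $\mathsf b$, $\mathsf b_0$ and $K$ in (2.8) gives (2.1), with the collisional time $\tau=k(y)(t-T)$. Its solution relaxes to $\mathbf M_0$. We subtract $G-\mathbf M_0$ and the local Maxwellian of $g$, as in the micro–macro method [22] and the theory of initial layers for relaxation systems [27]. Three difficulties remain.

1. *The choice of the weight.* Collisions act for an infinite collisional time, so the norm has to be dissipated by the linearised operator. The usual weight $1/M$ has this property, but its transport produces a factor $|z|^3$. We use $1/(M+\omega)$, where $\omega$ is an exponential tail whose height decreases with $\tau$. This single weight plays the role of Caflisch's splitting [3]. The damping in non-Gaussian weights is that of [5], and a decreasing exponent absorbs one power of $|z|$, as in [10, 23].
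2. *The top order.* The transport of the local Maxwellian loses a derivative. We add the linearised Maxwellian to the top order unknown. This costs only an integrable error, because $\omega$ decays in $\tau$.
3. *The residual force.* The coefficient $K_i/t$ is not integrable in time, and with two species no common translation removes it. We absorb it by the collisions when $kt\gtrsim1$ and by the spatial decay of $\mathbb E$ when $kt\lesssim1$, at the price of a slow growth of the energy. The moments do not drift, since $B$ is chosen so that $\sum_i\varrho_iK_i$ almost vanishes.

Variables of the type $(x/t,x-tv)$ are classical. See [12] and [17] for related uses.

## 3. Weighted estimates for the collision operator

Fix an integer $n\ge1$. For $U\in\mathcal U$, $s\ge1$, $\lambda\ge1$ and $0\le j\le n$, let
$$\mu_j=s^{(j-n)/8},\qquad\omega_j=(s+\langle z\rangle^8)^{j-n-4}e^{-\lambda\langle z\rangle},\qquad N_j=\mu_jM+\omega_j,$$
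$$\nu_j=\frac{\langle z\rangle^{-1}\mu_jM+\langle z\rangle^{-2}\omega_j}{N_j}\in\big[\langle z\rangle^{-2},\langle z\rangle^{-1}\big].$$
We define
$$\langle h,h'\rangle_j=\sum_i\int\frac{h_ih_i'}{c_iN_j},\qquad|h|_j^2=\langle h,h\rangle_j,$$
$$[h]_j^2=\sum_i\int\frac{|\nabla h_i|_A^2+\nu_jh_i^2}{c_iN_j},\qquad\mathcal S_j(h)=\sum_i\int\frac{h_i^2}{c_i}\,\partial_s\frac1{N_j}.$$
Constants may depend on $n$ and on an upper bound for $\lambda$, but never on $s$. Note that
$$|\langle z\rangle^{-1}h|_j\le[h]_j\le|h|_j+|\nabla h|_j.\tag{3.1}$$

**Lemma 3.1.** *We have*
$$\omega_j\le s^{-4}\mu_je^{-\lambda\langle z\rangle},\qquad N_j\lesssim\mu_je^{-\lambda\langle z\rangle},\qquad|\nabla\log N_j|_A^2\lesssim\nu_j,\tag{3.2}$$
$$s^{2\delta}\langle z\rangle^4N_{j-1}\lesssim N_j,\qquad\langle z\rangle^4\mu_jM\lesssim s^{1/2}N_j,\qquad0\le-\partial_sN_j\lesssim s^{-1/2}\nu_jN_j.\tag{3.3}$$

*Proof.* The first two bounds in (3.2) are immediate. The third follows by convexity from $|\nabla\log M|_A^2\lesssim\langle z\rangle^{-1}$ and $|\nabla\log\omega_j|_A^2\lesssim\langle z\rangle^{-3}$.

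In (3.3), the terms containing $\omega$ are handled by $s+\langle z\rangle^8\ge s^{1/2}\langle z\rangle^4$. For those containing $M$, the bounds are clear where $\langle z\rangle^4\le s^{1/16}$. Elsewhere $s\le\langle z\rangle^{64}$, so that $\langle z\rangle^lM\lesssim_l\omega_j$ for every $l$. $\square$

Consequently, for every $l$,
$$\|h\|_{L^2_l}\lesssim\mu_j^{1/2}|h|_j,\qquad\|h\|_{H^1_l}\lesssim\mu_j^{1/2}[h]_j,\qquad|\langle z\rangle^l\mathbf M|_j\lesssim\mu_j^{-1/2},\tag{3.4}$$
$$|\langle z\rangle^2h|_j\lesssim s^{-\delta}|h|_{j-1},\qquad|h|_j+[h]_j\lesssim s^{-\delta}[h]_{j-1}.\tag{3.5}$$
Moreover, with $\varphi_i=h_i/(c_iN_j)$,
$$[h]_j^2\approx\int N_j\big(|\nabla\varphi|_A^2+\nu_j|\varphi|^2\big)=\mu_j\|\varphi\|_M^2+\int\omega_j\big(|\nabla\varphi|_A^2+\langle z\rangle^{-2}|\varphi|^2\big).\tag{3.6}$$

**Lemma 3.2.** *We have*
$$|\langle Q(h',h''),h\rangle_j|\lesssim\big(\|h'\|_{L^2_4}[h'']_j+\|\nabla h'\|_{L^2_4}|h''|_j\big)[h]_j.\tag{3.7}$$
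*If $|p|+|\nabla p|\le\langle z\rangle^lM$, then*
$$|\langle Q(p,h'),h\rangle_j|+|\langle Q(h',p),h\rangle_j|\lesssim_l\big(|h'|_j+[h']_j\big)[h]_j.\tag{3.8}$$

*Proof.* Let $(\mathbf e_a)$ be the canonical basis of $\mathbb R^3$. With $\varphi$ as in (3.6),
$$\langle Q(h',h''),h\rangle_j=\sum_i\int\Big(-A[\bar h'](\nabla h_i'',\nabla\varphi_i)+h_i''\sum_aA[\partial_a\bar h'](\mathbf e_a,\nabla\varphi_i)\Big).$$
Then (2.2), the Cauchy–Schwarz inequality and (3.6) give (3.7). Together with (3.1) and (3.4), this implies (3.8). $\square$

**Proposition 3.3.** *There is $\eta_0>0$ with the following property. Suppose that $\bar g\ge0$, $\Pi g=U$ and $\|\bar g-M\|_*\le\eta_0+C_0/s$. If $\Pi h=0$, then*
$$\langle Q(g,h)+Q(h,\mathbf M),h\rangle_j+\mathcal S_j(h)\le-c[h]_j^2+Cs^{-2}|h|_j^2,$$
*where $c,C>0$ may depend on $C_0$.*

*Proof.* We drop the index $j$ and let $\varphi$ be as in (3.6). Write $\omega=e^{-\phi(|z|)}$, so that $\phi'\approx|z|/\langle z\rangle$ and $|\phi''|\lesssim1$. For scalar $p$, with $\hat z=z/|z|$,
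$$\frac{Q(p,\omega)}\omega=(\phi'^2-\phi'')A[p](\hat z,\hat z)-\frac{\phi'}{|z|}\operatorname{tr}_{z^\perp}A[p]+8\pi p.$$
We have $|\hat z|_A^2=\langle z\rangle^{-3}$, and $|\xi|_A^2=\langle z\rangle^{-1}$ for unit vectors $\xi\perp z$. Also, $|Q(p,M)|\lesssim\|p\|_*\langle z\rangle^{-1}M$ by (2.2). Lemma 2.2 thus gives
$$|Q(p,N)|\lesssim\|p\|_*\,\nu N,\qquad Q(M,\omega)\le\big(-c\langle z\rangle^{-2}+C\mathbb 1_{|z|\le C}\big)\omega.\tag{3.9}$$

*Large $s$.* Write $h=\mu\mathbf M\varphi+\tilde h$, with $\tilde h_i=c_i\omega\varphi_i$. By (3.2) and (3.6),
$$\|\tilde h\|_{H^1_4}\lesssim s^{-2}\mu^{1/2}[h].\tag{3.10}$$
We estimate five contributions.

- As $\Pi h=0$, we have $\mu\Pi(\mathbf M\varphi)=-\Pi\tilde h$. Lemma 2.3 and (3.10) give
$$\mu\langle Q(\mathbf M,\mathbf M\varphi)+Q(\mathbf M\varphi,\mathbf M),h\rangle\le-c\mu\|\varphi\|_M^2+Cs^{-4}[h]^2.$$
- On bounded sets, $\omega\lesssim s^{-4}\mu M$. Hence (2.3), (2.4) and (3.9) give
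$$\langle Q(\mathbf M,\tilde h),h\rangle\le-c\int\omega\big(|\nabla\varphi|_A^2+\langle z\rangle^{-2}|\varphi|^2\big)+Cs^{-4}[h]^2.$$
- By (3.7), (3.4) and (3.10), $|\langle Q(\tilde h,\mathbf M),h\rangle|\lesssim s^{-2}[h]^2$.
- By (2.4), (2.2) and (3.9), $|\langle Q(g-\mathbf M,h),h\rangle|\lesssim\|\bar g-M\|_*[h]^2$.
- By (3.3), $\mathcal S(h)\lesssim s^{-1/2}[h]^2$.

In view of (3.6), their sum is at most $-c[h]^2$ if $\eta_0$ is small and $s\ge s_*(C_0)$.

*Bounded $s$.* For $s\le s_*$, apply (2.3), (2.4) and (3.9) with $p=\bar g$. This gives $\langle Q(g,h),h\rangle\le-c[h]^2+C|h|^2$. The second form in (1.2) yields $|\langle Q(h,\mathbf M),h\rangle|\lesssim|h|^2$, and (3.3) yields $\mathcal S(h)\lesssim|h|^2$. As $1\le s_*^2s^{-2}$, the result follows. $\square$

## 4. The asymptotic Landau equations

We use two results on the scalar equation $\partial_\tau p=Q(p,p)$.

- Guillen–Silvestre [13, Theorem 1.1]: along a nonnegative, smooth, rapidly decaying solution, the Fisher information $\int|\nabla p|^2/p$ is nonincreasing.
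- Carrapatoso–Desvillettes–He [4, Theorem 2]: consider a global weak solution of mass $1$, mean $0$ and temperature $1$, whose data have finite entropy and a finite moment of order $l>19/2$. Its entropy relative to the Maxwellian is at most $C(1+\tau)^{-b}$ for every $0<b<\frac{2l^2-25l+57}{9(l-2)}$. The constant depends only on $b$ and on the initial entropy and moment.

**Proposition 4.1.** *The solution of (2.1) is global. The function $R=G-\mathbf M_0$ satisfies $\Pi R=0$ and, for all $a,\alpha,l$,*
$$|\partial_\tau^a\partial^\alpha R|(\tau,y,z)\lesssim(1+\tau)^{-l}e^{-l|z|}.$$

*Proof.* All bounds are uniform in $y$.

*Step 1: polynomial bounds.* The sum $p=\bar G(\cdot,y,\cdot)$ solves the scalar equation. Since $p(0)\ge0$, Taylor's formula on unit balls gives $|\nabla p(0)|^2\lesssim p(0)e^{-|z|}$, so the initial Fisher information is bounded. By [13] and Sobolev's inequality, $\|p\|_{L^3}\lesssim1$. Hence $\|A[p]\|_{L^\infty}\lesssim1$. The proof of (2.3) also applies to $p$: the conserved energy confines the mass, and the $L^3$ bound excludes concentration.

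For $W=\langle z\rangle^{2l}$ with $l\in\mathbb N$,
$$\frac d{d\tau}\int pW=\int p\,A[p]:\nabla^2W-2\iint p(z)p(z')\frac{(z-z')\cdot(\nabla W(z)-\nabla W(z'))}{|z-z'|^3}.$$
The double integral is nonnegative by convexity of $W$. By induction on $l$, all moments grow at most polynomially. Denoting by $\mathsf P$ any constant multiple of a power of $1+\tau$, we get $\|p\|_{L^2_l}\le\mathsf P$ for every $l$.

Fix $m\ge1$ and let $X=1+\|\langle z\rangle^{-3/2}p\|_{H^{m+1}}$. Interpolation between weighted Sobolev spaces gives
$$\|\langle z\rangle^lp\|_{H^b}\le\mathsf PX^{b/(m+1)},\qquad0\le b<m+1.$$
Since $|\hat{\mathsf a}(\xi)|\lesssim|\xi|^{-2}$, we have $\|\nabla^aA[p]\|_{L^\infty}\lesssim\|p\|_{H^{a-1/4}}$ for $a\ge1$. The divergence form of the equation now yields
$$\frac d{d\tau}\|\nabla^mp\|_{L^2}^2\le-c\|\langle z\rangle^{-3/2}\nabla^{m+1}p\|_{L^2}^2+C\sum_{a=1}^{m+1}\int|\nabla^aA[p]|\,|\nabla^{m+1-a}p|\,|\nabla^{m+1}p|.$$
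The right side is at most $-cX^2+\mathsf PX^{2-\frac1{4(m+1)}}\le\mathsf P$. All Schwartz seminorms of $p$ therefore grow at most polynomially. By Proposition 2.1, $G$ is global.

*Step 2: relaxation of the sum.* The scalar equation is invariant under $p\mapsto ap(a\tau,u+bz)$, so [4] applies for every $l$. By the Csiszár–Kullback–Pinsker inequality, $\|\bar R\|_{L^1}$ decays faster than any power of $\tau$. Interpolating with Step 1, we obtain $\|\bar R\|_*\lesssim(1+\tau)^{-1}$.

*Step 3: weighted bounds.* We use Section 3 with arbitrary $n$ and $\lambda$, and with $s=1+\tau$, $U=U_0(y)$. Let
$$\mathsf e_j^2=\sum_{|\alpha|\le j}|\partial^\alpha R|_{|\alpha|}^2,\qquad\mathsf d_j^2=\sum_{|\alpha|\le j}[\partial^\alpha R]^2_{|\alpha|}.$$
We claim that $\sup_\tau\mathsf e_j^2+\int_0^\infty\mathsf d_j^2\,d\tau\lesssim1$ for $0\le j\le n$. We have
$$\partial_\tau R=Q(G,R)+Q(R,\mathbf M_0),\qquad\Pi\partial^\alpha R=0.$$
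By Step 2, Proposition 3.3 applies with $g=G$. Together with Grönwall's inequality, it settles $j=0$.

Let $|\alpha|=j\ge1$ and assume the claim for $j-1$. Besides $Q(G,\partial^\alpha R)+Q(\partial^\alpha R,\mathbf M_0)$, the differentiated equation contains
$$Q(\partial^\beta\mathbf M_0,\partial^\gamma R),\quad Q(\partial^\gamma R,\partial^\beta\mathbf M_0),\quad Q(\partial^\beta R,\partial^\gamma R),\qquad\beta+\gamma=\alpha,\quad|\gamma|<j.$$
By Lemma 3.2, (3.4) and (3.5), their scalar products with $\partial^\alpha R$ are bounded by
$$C\big((1+\mathsf e_j)\mathsf d_{j-1}+s^{-\delta}\mathsf e_{j-1}\mathsf d_j\big)[\partial^\alpha R]_j.$$
Therefore
$$\frac d{d\tau}\sum_{|\alpha|=j}|\partial^\alpha R|_j^2+c\,\mathsf d_j^2\le C(1+\mathsf e_j^2)(\mathsf d_{j-1}^2+s^{-2})+Cs^{-2\delta}\mathsf d_j^2.$$
The last term is absorbed for large $s$. For bounded $s$, all the norms are bounded by Step 1. Grönwall's inequality proves the claim.

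By (3.2), $\|e^{\lambda\langle z\rangle/2}\partial^\alpha R\|_{L^2_z}\lesssim s^{(|\alpha|-n)/16}$. Since $n$ and $\lambda$ are arbitrary, Sobolev's inequality gives the statement for $a=0$. The time derivatives are then obtained from the equation. $\square$

## 5. Set up of the bootstrap argument

**5.1. Decomposition of the solution.** We return to (2.8). The time $T$ will be large, and then $\epsilon\le1/T$ will be small. Implicit constants depend neither on $T$ nor on $\epsilon$. Set
$$s=1+k(y)(t-T),\qquad w=\epsilon\langle y\rangle^{-2},\qquad\lambda=1+t^{-1/2},\qquad n=8.$$
We have $|\partial^\beta k|\lesssim k$ and $|\partial^\beta s|\lesssim s$. Each of $k,s,w$ varies by a bounded factor on cubes of bounded size. Moreover, $s\le1+kt\le2s$, and
$$s\le t,\qquad\frac1t\le\frac ks+\frac1{ts},\qquad\int_t^\infty\frac{w\,dt'}{t's(t')^\delta}\lesssim\sqrt\epsilon\,s(t)^{-\delta}.\tag{5.1}$$
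Indeed, if $kt\ge1$, the integral is $O(ws^{-\delta})$. Otherwise $s\le2$ and the integral is $O(w(1+\log(1/k)))$, where $\log(1/k)\lesssim\log(1/\epsilon)+\langle y\rangle$.

From now on, $G$ and $R$ are evaluated at $\tau=s-1$. By Proposition 4.1,
$$\partial_tR=kQ(G,G),\qquad|\partial^\alpha R|\lesssim s^{-l}e^{-l|z|}\quad\text{for all }\alpha,l.\tag{5.2}$$
Let $U(t,y)=\Pi g$, $V=U-U_0$ and $\mathbf M=\mathbf M_U$. We define the remainder $r$ by
$$g=\mathbf M+R+r,\qquad\text{so that}\quad\Pi\partial^\alpha r=0\ \text{ for all }\alpha.$$
The norms of Section 3 are taken with the parameters $(U,s,\lambda)$. We introduce the following functions of $(t,y)$:
$$\mathcal E=\sum_{|\alpha|\le8}\big(|\partial^\alpha V|+|\partial^\alpha r|_{|\alpha|}\big),\qquad\mathcal D_j=\sum_{|\alpha|\le j}[\partial^\alpha r]_{|\alpha|},\qquad\mathcal L=\sum_{|\alpha|\le4}|\partial^\alpha r|_{|\alpha|+3}.$$
We set $\mathcal D=\mathcal D_8$ and $\mathcal D_{-1}=0$. The letter $\Omega$ denotes any unit cube of $\mathbb R^3_y$, and $\Omega^*$ the concentric cube of side $5$.

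Our bootstrap assumptions on an interval $[T,T_*)$ are
$$\sup_\Omega\|s^{-\delta}\mathcal E\|_{L^2(\Omega)}\le\eta,\qquad\|V\|_{C^4}\le\eta.\tag{BA}$$
Here $\eta\le1$ is small, so that in particular $U\in\mathcal U$.

**5.2. Consequences of the bootstrap assumptions.** Every product of derivatives of $U$, $r$, $\mathbb E$ and $K$ below carries at most nine derivatives in $(t,y)$. Hence at most one of its factors carries five or more. In particular, for $a\le2$ and $|\beta|\le8$,
$$|\nabla_z^a\partial^\beta\mathbf M|\lesssim(1+\mathbb 1_{|\beta|\ge5}\,\mathcal E)\langle z\rangle^{18}M,\qquad|\nabla_z^a\partial^\beta(\mathbf M-\mathbf M_0)|\lesssim\mathcal Ee^{-c|z|^2}.\tag{5.3}$$

**Lemma 5.1.** *Under (BA),*
$$|\partial^\alpha V|\lesssim\eta s^\delta\quad(|\alpha|\le6),\qquad\|\partial^\alpha r\|_{L^2_6}\lesssim\eta s^{-\delta}\quad(|\alpha|\le5),\tag{5.4}$$
$$\mathcal L\lesssim\eta,\qquad\|\mathcal L(\mathcal E+\mathcal D)\|_{L^2(\Omega)}\lesssim\eta\|\mathcal D\|_{L^2(\Omega)}.\tag{5.5}$$

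*Proof.* For $V$, use Sobolev's inequality. Next, $|\partial_y^\beta N_j|\lesssim\langle z\rangle^{2|\beta|}N_j$ for $|\beta|\le2$. Apply the embedding $H^2(\Omega;L^2_z)\subset L^\infty(\Omega;L^2_z)$ to $N_j^{-1/2}h$. With (3.5), we get
$$\sup_\Omega|h|_j\lesssim\sum_{|\beta|\le2}\big\|\,|\partial_y^\beta h|_{j-2+|\beta|}\big\|_{L^2(\Omega)},\qquad2\le j\le8.$$
Take $h=\partial^\alpha r$. The choice $j=|\alpha|+2$ and (3.4) give (5.4), since $\mu_7^{1/2}=s^{-2\delta}$. The choice $j=|\alpha|+3$ and (3.5) give
$$\sup_\Omega\mathcal L\lesssim\min\big(\|s^{-\delta}\mathcal E\|_{L^2(\Omega)},\|s^{-\delta}\mathcal D\|_{L^2(\Omega)}\big),$$
which implies (5.5). $\square$

By Sobolev's inequality in $z$, we deduce $\|\partial^\alpha r\|_*\lesssim\eta s^{-\delta}$ for $|\alpha|\le3$. Thus Proposition 3.3 applies to $g$ if $\eta$ is small.

We also set
$$\mathcal H=1+\mathcal E+w^{-1}\sum_{|\beta|\le8}|\partial^\beta K|,\qquad\vartheta=t^{-7/4}+\frac wt.$$

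**Lemma 5.2.** *Under (BA),*
$$\|\mathcal H\|_{L^2(\Omega)}\lesssim1+\|\mathcal E\|_{L^2(\Omega^*)},\qquad\|B\|_{C^4}\lesssim\epsilon\log t.\tag{5.6}$$
*For $|\beta|\le4$ and $|\alpha|\le8$,*
$$|\partial^\beta K|\lesssim w,\qquad|\partial^\beta(1-J_t)(\chi\mathbb E)|\lesssim wt^{-\delta},\qquad|\partial^\alpha\mathsf b|+|\partial^\alpha\mathsf b_0|\lesssim t^{-7/4}\langle z\rangle.\tag{5.7}$$

*Proof.* For $|\beta|\le4$ we have $|\partial^\beta(k\varrho_i)|\lesssim\epsilon\langle y\rangle^{-4}$, hence $|\partial^\beta\mathbb E|\lesssim w$. This gives the bounds on $B$ and on $\partial^\beta K$.

The field $\mathbb E$ is curl free, with divergence $k\sum_iq_i\varrho_i$. By interior elliptic regularity, on the cube of side $3$ concentric with $\Omega$,
$$\|\mathbb E\|_{H^8}+\|\chi\mathbb E\|_{H^8}\lesssim w\big(1+\|\mathcal E\|_{L^2(\Omega^*)}\big)\lesssim ws^\delta.$$
This proves the bound on $\mathcal H$. It also bounds six derivatives of $\chi\mathbb E$ by $Cws^\delta$. As the mollifier is radial, $|\partial^\beta(1-J_t)(\chi\mathbb E)|\lesssim t^{-2\delta}ws^\delta\le wt^{-\delta}$.

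Finally, $\|J_t(\chi\mathbb E)\|_{C^9}\lesssim t^{5\delta}$, so $\|B\|_{C^9}\lesssim t^{5\delta}$. The derivatives of $\mathsf b$ and $\mathsf b_0$ up to order $8$ are therefore $O(t^{-2+5\delta}\log(t)\langle z\rangle)$. $\square$

**Lemma 5.3.** *Under (BA),*
$$|\partial^\beta\partial_tU|\lesssim\vartheta\quad(|\beta|\le3),\qquad|\partial^\beta\partial_tU|\lesssim\vartheta\mathcal H\quad(|\beta|\le7),\tag{5.8}$$
$$|\partial^\beta\partial_tU|\lesssim t^{-3/2}+\frac w{ts^\delta}\quad(|\beta|\le4),\qquad\|\partial_t\varrho_i\|_{C^1}\lesssim\frac{\log^2t}{t^2}.\tag{5.9}$$

*Proof.* Applying $\Pi$ to (2.8) gives
$$\partial_tU=-\Pi(\mathsf b\cdot\nabla g+\mathsf b_0g)-\frac1t\Big(0,\ \sum_i\varrho_iK_i,\ 2\sum_iK_i\cdot\int zg_i\,dz\Big).\tag{5.10}$$
Then (5.8) follows from (5.2)–(5.4), (5.7) and the definition of $\mathcal H$.

For $|\beta|\le4$, the first term of (5.10) contributes $O(t^{-7/4}s^\delta)$. In the second term, we use
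$$\sum_i\varrho_iK_i=\varrho\,(1-J_t)(\chi\mathbb E),\qquad\int zg_i\,dz=\varrho_iu+\int z(R_i+r_i)\,dz.$$
By (5.7), (5.2) and (5.4), it contributes $O(wt^{-1}s^{-\delta})$.

The mass components of (5.10) contain only the first term. Their $C^1$ norms involve at most two derivatives of $g$ and $B$, so (5.6) gives the last bound. $\square$

## 6. Estimates of the error terms

**6.1. The commuted equations.** By (2.8) and (5.2),
$$(Y+\mathsf b_0)r=k\mathcal C-(Y+\mathsf b_0)\mathbf M-(Y-\partial_t+\mathsf b_0)R,$$
where $\mathcal C=Q(g,g)-Q(G,G)$. We have $\Pi\mathcal C=0$ and
$$\mathcal C=Q(g,r)+Q(r,\mathbf M)+Q(r,R)+Q(\mathbf M-\mathbf M_0,R)+Q(R,\mathbf M-\mathbf M_0).$$
We estimate the unknowns
$$h_\alpha=\partial^\alpha r\quad(|\alpha|\le7),\qquad h_\alpha=\partial^\alpha r+d\mathbf M[\partial^\alpha V]\quad(|\alpha|=8).$$
Note that $\partial^\alpha V=0$ if $\partial^\alpha$ contains a $z$-derivative. For $|\alpha|=8$ we have $\Pi h_\alpha=\partial^\alpha V$, and therefore
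$$|h_\alpha|_8\approx|\partial^\alpha r|_8+|\partial^\alpha V|.\tag{6.1}$$
These functions satisfy
$$Yh_\alpha=\partial^\alpha(k\mathcal C)+S^1_\alpha+S^2_\alpha,\tag{6.2}$$
with
$$S_\alpha^1=Y(h_\alpha-\partial^\alpha r)-\partial^\alpha(Y+\mathsf b_0)\mathbf M-\partial^\alpha(Y-\partial_t+\mathsf b_0)R,\qquad S_\alpha^2=[Y,\partial^\alpha]r-\partial^\alpha(\mathsf b_0r).$$
For $0\le j\le8$, let
$$\mathcal N_j=\sum_{|\alpha|=j}|h_\alpha|_j^2,\qquad\mathcal I_j=\sum_{|\alpha|=j}\Big(2\big\langle k^{-1}\partial^\alpha(k\mathcal C),h_\alpha\big\rangle_j+\mathcal S_j(h_\alpha)\Big).$$

**6.2. The collision terms.**

**Proposition 6.1.** *Under (BA), at every $(t,y)$,*
$$\mathcal I_j\le-c\sum_{|\alpha|=j}[\partial^\alpha r]_j^2+C\big(\mathcal D_{j-1}^2+\mathcal L^2(\mathcal E+\mathcal D)^2+s^{-2}\mathcal E^2\big).$$

*Proof.* For $|\alpha|=j$, write
$$k^{-1}\partial^\alpha(k\mathcal C)=Q(g,\partial^\alpha r)+Q(\partial^\alpha r,\mathbf M)+\mathcal C_\alpha.$$
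We first prove that, for every $h$,
$$|\langle\mathcal C_\alpha,h\rangle_j|\lesssim\Gamma_j[h]_j,\qquad\Gamma_j=\mathcal D_{j-1}+\mathcal L(\mathcal E+\mathcal D)+s^{-2}\mathcal E.\tag{6.3}$$
The function $\mathcal C_\alpha$ is a linear combination, with bounded coefficients independent of $z$, of two kinds of terms. In both, $|\beta|+|\gamma|\le j$.

- The terms $Q(\partial^\beta g,\partial^\gamma r)$ and $Q(\partial^\gamma r,\partial^\beta\mathbf M)$, with $|\gamma|<j$. By Lemma 3.2, (3.4) and (5.2)–(5.4), they contribute at most
$$C\big(1+\mathbb 1_{|\beta|\ge5}(\mathcal E+\mathcal D)\big)\big(|\partial^\gamma r|_j+[\partial^\gamma r]_j\big)[h]_j.$$
By (3.5), $|\partial^\gamma r|_j+[\partial^\gamma r]_j\lesssim\mathcal D_{j-1}$. If $|\beta|\ge5$, then $|\gamma|\le3$ and $j\ge|\gamma|+5$, so this quantity is also $O(\mathcal L)$ by (3.1) and (3.5).
- The terms $Q(\partial^\gamma r,\partial^\beta R)$, $Q(\partial^\gamma(\mathbf M-\mathbf M_0),\partial^\beta R)$ and $Q(\partial^\beta R,\partial^\gamma(\mathbf M-\mathbf M_0))$. By the second form in (1.2), (5.2) and (5.3), any such term $Z$ satisfies $|Z|\lesssim s^{-l}e^{-3|z|}(\mathcal E+|\partial^\gamma r|)$ for every $l$. Since $N_j\ge\omega_j$, we get $|\langle z\rangle Z|_j\lesssim s^{-2}\mathcal E$, and we apply (3.1).

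This proves (6.3). For $j\le7$, the statement follows from Proposition 3.3, $\mathcal S_j\ge0$ and Young's inequality.

Now let $j=8$, so that $N_8=M+\omega_8$. Write $d\mathbf M[\partial^\alpha V]=(c_iM\psi_i)_i$ and $\tilde h_i=c_i\omega_8\psi_i$. Then
$$\frac{h_{\alpha,i}}{c_iN_8}=\frac{\partial^\alpha r_i-\tilde h_i}{c_iN_8}+\psi_i,\qquad[\tilde h]_8\lesssim s^{-2}\mathcal E.$$
As $\Pi\partial^\alpha(k\mathcal C)=0$, the collision invariant $\psi$ does not contribute to the scalar product. By Lemma 3.2 and (6.3),
$$\big|\langle k^{-1}\partial^\alpha(k\mathcal C),\tilde h\rangle_8\big|\lesssim\big([\partial^\alpha r]_8+\mathcal E+\Gamma_8\big)s^{-2}\mathcal E.$$
Finally, $0\le\partial_sN_8^{-1}\le4\omega_8/N_8^2$, so that $\mathcal S_8(h_\alpha)\le2\mathcal S_8(\partial^\alpha r)+Cs^{-4}\mathcal E^2$. We conclude as for $j\le7$. $\square$

**6.3. The transport terms.** For $\Lambda\ge1$ and $y_0\in\mathbb R^3$, let
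$$\zeta(t,y)=s^{-2\delta}\exp\Big(\frac\Lambda s-\langle y-y_0\rangle\Big),\qquad\mathcal R=\epsilon k\mathcal D^2+\Big(t^{-5/4}+\frac w{t\sqrt s}+\epsilon\frac ks\Big)\mathcal H^2.$$

**Proposition 6.2.** *Under (BA), if $T$ is large enough in terms of $\Lambda$, then*
$$\frac d{dt}\int\zeta\mathcal N_j\,dy\le\int\zeta\Big(k\mathcal I_j-\Big(2\delta\frac ks+\Lambda\frac k{s^2}\Big)\mathcal N_j+C_\Lambda\mathcal R\Big)dy.$$

*Proof.* Since $Y_i$ is divergence free, the left side equals
$$\sum_{|\alpha|=j}\sum_i\iint\frac\zeta{c_iN_j}\Big(2h_{\alpha,i}Y_ih_{\alpha,i}+h_{\alpha,i}^2\,Y_i\log\frac\zeta{c_iN_j}\Big)dz\,dy.$$
The integrations by parts are justified because $f$ is regular. Let
$$\mathcal T_j=\sum_{|\alpha|=j}\sum_i\int\langle z\rangle\frac{\omega_j}{N_j}\frac{h_{\alpha,i}^2}{c_iN_j}\,dz.$$
We will use two consequences of (3.3) and (3.1):
$$\langle z\rangle+\langle z\rangle^3\frac{\mu_jM}{N_j}\lesssim s^{1/2}+\langle z\rangle\frac{\omega_j}{N_j},\qquad|\langle z\rangle^{-1}\partial^\alpha r|_j\le\min(\mathcal E,\mathcal D).\tag{6.4}$$

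*The weight.* We have
$$Y_i\log\frac\zeta{c_iN_j}=-2\delta\frac ks-\Lambda\frac k{s^2}-k\frac{\partial_sN_j}{N_j}-\frac{\langle z\rangle}{2t^{3/2}}\frac{\omega_j}{N_j}+Z_i,$$
where, by (5.7) and (5.8),
$$|Z_i|\lesssim_\Lambda t^{-7/4}\Big(\langle z\rangle+\langle z\rangle^3\frac{\mu_jM}{N_j}\Big)+\frac wt\Big(1+\langle z\rangle^2\frac{\mu_jM}{N_j}\Big).$$
The third term gives $k\sum_\alpha\mathcal S_j(h_\alpha)$, and the fourth gives $-\frac12t^{-3/2}\mathcal T_j$.

For the last term in the bound on $Z_i$, we separate the two parts of $h_\alpha$. On $\partial^\alpha r$, we use $\langle z\rangle^2\mu_jM/N_j\lesssim s^{1/2}\langle z\rangle^{-2}$. On the other part, we use $|\langle z\rangle\,d\mathbf M[\partial^\alpha V]|_8\lesssim\mathcal E$. By (6.4), after integration in $z$, the contribution of $Z_i$ is at most $C_\Lambda\zeta$ times
$$t^{-7/4}\big(\mathcal T_j+s^{1/2}\mathcal H^2\big)+\frac wt\Big(\mathcal H^2+s^{1/2}\mathcal H\min(\mathcal E,\mathcal D)\Big).\tag{6.5}$$

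*The term $S^1_\alpha$.* Nine derivatives can fall on a single factor $U$ only if $\partial^\alpha$ consists of eight $y$-derivatives. The corresponding terms combine into
$$d\mathbf M[Y\partial^\alpha V]-d\mathbf M[Y\partial^\alpha U]=-d\mathbf M[\mathsf b\cdot\nabla\partial^\alpha U_0],$$
and all derivatives of $U_0$ are bounded.

Every other term contains exactly one factor among $\partial^\beta\partial_tU$ with $|\beta|\le7$, $\partial^\beta\mathsf b$, $\partial^\beta\mathsf b_0$ and $t^{-1}\partial^\beta K$. At most one of its factors carries five or more derivatives. Hence (5.2), (5.7), (5.8) and (3.4) give
$$|\langle z\rangle S_\alpha^1|_j\lesssim\vartheta\mathcal H\mu_j^{-1/2}.$$
For $j\le7$, we have $\mu_j\ge1/s$, so $|\langle S^1_\alpha,h_\alpha\rangle_j|\lesssim\vartheta s^{1/2}\mathcal H\min(\mathcal E,\mathcal D)$. For $j=8$, we have $\mu_8=1$, and the bound is $C\vartheta\mathcal H\mathcal E$. Both are controlled by (6.5).

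*The term $S^2_\alpha$.* By (5.7),
$$|S^2_\alpha|\lesssim\Big(t^{-7/4}\langle z\rangle+\frac wt\Big)\sum_{|\gamma|\le j}|\partial^\gamma r|+\frac wt\mathcal H\sum_{|\gamma|\le j-4}|\partial^\gamma r|.$$
The last sum arises when at least five derivatives fall on $K$. Its norm $|\cdot|_j$ is $O(\mathcal L)=O(1)$. For $|\gamma|<j$, (3.5) gives $|\langle z\rangle\partial^\gamma r|_j\lesssim\mathcal E$. For $|\gamma|=j$, we have $|\langle z\rangle(\partial^\gamma r-h_\gamma)|_j\lesssim\mathcal E$. Thus
$$|\langle S^2_\alpha,h_\alpha\rangle_j|\lesssim t^{-7/4}\sum_{|\gamma|=j}|\langle z\rangle^{1/2}h_\gamma|_j^2+\vartheta\mathcal H\mathcal E,$$
which is controlled by (6.5) in view of (6.4).

*Conclusion.* For large $T$, the term $C_\Lambda t^{-7/4}\mathcal T_j$ is absorbed by $-\frac12t^{-3/2}\mathcal T_j$. By (5.1) and $w\le\epsilon$, the rest of (6.5) is at most
$$\Big(t^{-5/4}+\epsilon\frac ks+\frac{2w}{t\sqrt s}\Big)\mathcal H^2+\frac{\epsilon k}{\sqrt s}\mathcal H\mathcal D\lesssim\mathcal R.\qquad\square$$

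## 7. Proof of Theorem 1.2

**7.1. Global existence.** Let
$$\mathcal N=\sum_{j=0}^8\sigma^j\mathcal N_j+\sum_{|\beta|\le7}|\partial^\beta V|^2.$$
We fix $\sigma>0$ so small that, in $\sum_j\sigma^j\mathcal I_j$, the terms $\mathcal D_{j-1}^2$ of Proposition 6.1 are absorbed by the dissipation of lower order. By (6.1), $\mathcal N\approx\mathcal E^2$. By (5.8) and (5.1), $\partial_t|\partial^\beta V|^2\lesssim\vartheta\mathcal H^2\lesssim\mathcal R$ for $|\beta|\le7$.

We next fix $\Lambda$ so large that $\Lambda ks^{-2}\mathcal N$ absorbs the terms $Cks^{-2}\mathcal E^2$. Propositions 6.1 and 6.2 then give
$$\frac d{dt}\int\zeta\mathcal N\,dy+c\int\zeta\Big(k\mathcal D^2+\frac ks\mathcal E^2\Big)dy\le C\int\zeta\big(k\mathcal L^2(\mathcal E+\mathcal D)^2+\mathcal R\big)dy.$$

Split $\mathbb R^3_y$ into unit cubes. The weights $\zeta,k,s,w$ vary by a bounded factor on each $\Omega^*$, so (5.5) and (5.6) imply
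$$\int\zeta k\mathcal L^2(\mathcal E+\mathcal D)^2\lesssim\eta^2\int\zeta k\mathcal D^2,\qquad\epsilon\int\zeta\frac ks\mathcal H^2\lesssim\epsilon\int\zeta\frac ks(1+\mathcal E^2).$$
For the other terms containing $\mathcal H$, we use $\|s^{-\delta}\mathcal H\|_{L^2(\Omega)}\lesssim1$. We now fix $\eta$ small. For small $\epsilon$, we obtain
$$\frac d{dt}\int\zeta\mathcal N\,dy\lesssim\int e^{-\langle y-y_0\rangle}\Big(t^{-5/4}+\frac w{t\sqrt s}+\frac{\epsilon k}{s^{1+2\delta}}\Big)dy.$$
Integrate in time, using (5.1) and $k\,dt=ds$, and take the supremum over $y_0$. This yields
$$\sup_\Omega\|s^{-\delta}\mathcal E(t)\|_{L^2(\Omega)}^2\lesssim\|\mathcal E(T)\|_{L^\infty}^2+T^{-1/4}+\sqrt\epsilon.\tag{7.1}$$
Similarly, (5.9) and (5.1) give
$$\|V(t)\|_{C^4}\lesssim\|\mathcal E(T)\|_{L^\infty}+T^{-1/2}+\sqrt\epsilon.\tag{7.2}$$

It remains to estimate the data at time $T$. There $B=0$, $s=1$ and
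$$g(T,y,z)=\frac{\kappa(y-z/T)}{\kappa(y)}\,\frac{f^\sharp(T)}{\epsilon\kappa}\Big(z,y-\frac zT\Big).$$
By Proposition 2.1 and the assumptions on $\kappa$, we have $g(T,y,z)-F(z,y)=O(1/T)+O_T(\epsilon)$ in $\mathcal P$. Since $r(T)=(g(T)-F)-(\mathbf M-\mathbf M_0)$, it follows that
$$\|\mathcal E(T)\|_{L^\infty}\le C/T+C_T\epsilon.\tag{7.3}$$

Choose $T$ large and then $\epsilon$ small. By (7.3), (BA) holds initially. By (7.1) and (7.2), it holds with $\eta/2$ in place of $\eta$ on any interval $[T,T_*)$ where it holds. The norms in (BA) are continuous in time along a regular solution.

If $T_*$ is finite, then (5.2)–(5.4) bound $\|\partial^\alpha g\|_*$ for $|\alpha|\le2$, and $B$ and $\mathbb E$ are bounded in $C^2$. Thus $A[\bar f]$, $E$ and $\bar f$ are bounded in $C^2$ up to $T_*$, and the solution extends by Proposition 2.1. It is therefore global, and (BA) holds on $[T,\infty)$.

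**7.2. Asymptotic behavior.** For $2\le t\le T$, the first two statements of the theorem follow from Proposition 2.1. We may thus assume $t\ge T$.

By (5.9) and (5.1), $U$ has a limit $U^\infty$, bounded in $C^1$, and
$$|U-U^\infty|\lesssim s^{-\delta},\qquad\|\varrho_i-\varrho_i^\infty\|_{C^1}\lesssim t^{-1}\log^2t.$$
The first statement follows, using the formula for $\mathbb E$ in Section 2.4. Together with (5.7), we also get $\|J_t(\chi\mathbb E)-\chi^\infty E^\infty\|_{C^1}\lesssim\epsilon t^{-\delta}$. Hence there is $B^\infty$ such that
$$\|B(t)+\log(t)\chi^\infty E^\infty-B^\infty\|_{C^1}\lesssim\epsilon t^{-\delta},\qquad\|B^\infty\|_{C^1}\lesssim\epsilon\log T.\tag{7.4}$$
Define
$$f^\infty(x,v)=k(v)\,\mathbf M_{U^\infty(v)}\big(x-B^\infty(v)\big),$$
which has the form given in the theorem.

Let $X=x+tv-\log(t)\chi^\infty(v)E^\infty(v)$, and let $(y,z)$ be the coordinates (2.7) of the point $(t,X,v)$. By (5.2) and Lemma 5.1,
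$$|f(t,X,v)-k(y)\mathbf M_{U^\infty(y)}(z)|\lesssim k(y)s^{-\delta}\langle z\rangle^{-6}.$$
Since $y-v=(z+B(t,y))/t$, (5.6) and (7.4) imply
$$|y-v|\lesssim\langle z\rangle\frac{\log t}t,\qquad|z-(x-B^\infty(v))|\lesssim\epsilon t^{-\delta}\langle z\rangle.$$
We apply the mean value theorem to $(y,z)\mapsto k(y)\mathbf M_{U^\infty(y)}(z)$. On the relevant segment, $k$ is at most $k(y)e^{C\langle z\rangle}$, and this factor is absorbed by the Gaussian. We obtain
$$|f(t,X,v)-f^\infty(x,v)|\lesssim k(y)\big(1+k(y)t\big)^{-\delta}\langle z\rangle^{-6}.$$
The right side increases with $k\le\epsilon$, which gives the uniform bound. The map $(x,v)\mapsto(y,z)$ is a measure preserving bijection, so the $L^1$ convergence follows by dominated convergence.

The first two statements characterize $f^\infty$, which is thus independent of the choice of $T$. For every large $T$, (7.2)–(7.4) give
$$\limsup_{\epsilon\to0}\big(\|U^\infty-U_0\|_{L^\infty}+\|B^\infty\|_{L^\infty}\big)\lesssim T^{-1/2}.$$
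Letting $T\to\infty$ proves the third statement. $\square$

**7.3. Proof of Corollary 1.3.** By Theorem 1.2,
$$f^\sharp(t,x,v)-f^\infty\big(x+\log(t)\chi^\infty(v)E^\infty(v),v\big)\to0\quad\text{in }L^1.$$
This settles the case $\chi^\infty\equiv0$. Otherwise, $\nabla\cdot E^\infty\ne0$ on the nonempty open set $\{\chi^\infty\ne0\}$. Hence $\chi^\infty E^\infty\neq0$ on a nonempty open set of velocities. As $f^\infty>0$, a positive amount of the mass of $f^\sharp(t)$ escapes to spatial infinity, which excludes convergence in $L^1$. $\square$

## Appendix A. Local existence

Consider on $\mathbb R^d$ the linear equation
$$\partial_tH=\mathsf A:\nabla^2H+\mathsf B\cdot\nabla H+\mathsf CH+S,\qquad\mathsf A\ge0,\tag{A.1}$$
where the coefficients, the source and the data are bounded together with all their spatial derivatives. By Oleinik's theory [26, Section 3.2], it has a unique solution in the same class, and positivity is preserved when $S=0$. If $\Theta_m$ denotes the $C^m$ norm of $(\mathsf A,\mathsf B,\mathsf C)$, then for $m\ge2$,
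$$\|H(t)\|_{C^m}\lesssim\|H(0)\|_{C^m}+\int_0^t\big(\Theta_2\|H\|_{C^m}+\Theta_m\|H\|_{C^2}+\|S\|_{C^m}\big)dt'.\tag{A.2}$$

To obtain (A.2), apply the maximum principle to $\sum_{|\alpha|\le m}|\partial^\alpha H|^2$. The terms in which exactly one derivative falls on $\mathsf A$ are absorbed by the dissipation, through Oleinik's inequality
$$|\partial\mathsf A:\nabla^2h|^2\lesssim\|\mathsf A\|_{C^2}\sum_a\mathsf A(\nabla\partial_ah,\nabla\partial_ah).$$
The other terms are bounded by interpolation between $C^2$ and $C^m$.

*Proof of Proposition 2.1.* Let $D=\nabla_v-t\nabla_x$. Then (1.1) reads
$$\partial_tf_i^\sharp=A[\bar f]^\sharp:D^2f_i^\sharp-q_iE^\sharp\cdot Df_i^\sharp+8\pi\bar f^\sharp f_i^\sharp.$$
For $\lambda\ge1$, each component of $H_\lambda=e^{\lambda\langle x\rangle}f^\sharp/\kappa$ solves (A.1) with $S=0$. On bounded time intervals,
$$\Theta_m\lesssim_\lambda\|(A[\bar f],E,\bar f)\|_{C^m}\lesssim\|H_1\|_{C^m},$$
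because the convolutions with $\mathsf a$ and $x/|x|^3$ map $L^1\cap L^\infty$ into $L^\infty$.

We iterate, computing the coefficients from the previous nonnegative iterate. By (A.2), the iterates are bounded in all the norms $\|H_\lambda\|_{C^m}$ on an interval whose length depends only on $\|H_1(0)\|_{C^2}$. By the maximum principle, they contract in $\|H_1\|_{C^0}$. This gives existence, and the same difference estimate gives uniqueness. The continuation criterion follows from (A.2), used first with $m=2$ and then with arbitrary $m$.

On $[0,T]$, we have $\|H_1(t)\|_{C^2}\lesssim_T\epsilon+\int_0^t\|H_1\|_{C^2}^2$. For small $\epsilon$, the solution thus exists up to time $T$, and $f^\sharp/\kappa=O_T(\epsilon)$ in $\mathcal P$. The equation then gives $\partial_tf^\sharp/\kappa=O_T(\epsilon^2)$, which proves the second statement.

The same iteration solves (2.1) locally. For its continuation criterion, apply (A.2) in the variable $z$, for fixed $y$, to $e^{\lambda\langle z\rangle}G$. Then apply it to $e^{\lambda\langle z\rangle}\partial_y^\beta G$, by induction on $|\beta|$. The source consists of terms already controlled and of $Q(\partial_y^\beta G,G)$. The latter is linear in $\partial_y^\beta G$ and loses no derivative, so Grönwall's inequality applies. $\square$

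## References

[1] C. Bardos, P. Degond, Global existence for the Vlasov–Poisson equation in 3 space variables with small initial data, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 2 (1985).

[2] L. Bigorgne, Scattering map for the Vlasov–Maxwell system around source-free electromagnetic fields, arXiv preprint, December 2023.

[3] R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, *Comm. Pure Appl. Math.* 33 (1980).

[4] K. Carrapatoso, L. Desvillettes, L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case, *Arch. Ration. Mech. Anal.* 224 (2017); arXiv:1510.08704.

[5] K. Carrapatoso, S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, *Ann. PDE* 3 (2017).

[6] S. Chaturvedi, Stability of vacuum for the Landau equation with hard potentials, arXiv:2001.07208.

[7] S. Chaturvedi, J. Luk, Linear stability of traveling Maxwellians for Landau equation with very soft potentials, arXiv:2608.18407.

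[8] S. Chaturvedi, J. Luk, T. T. Nguyen, The Vlasov–Poisson–Landau system in the weakly collisional regime, *J. Amer. Math. Soc.* 36 (2023).

[9] S.-H. Choi, S. Kwon, Modified scattering for the Vlasov–Poisson system, *Nonlinearity* 29 (2016).

[10] R. Duan, T. Yang, H. Zhao, Global solutions to the Vlasov–Poisson–Landau system, arXiv:1112.3261.

[11] P. Flynn, Local well-posedness of the Vlasov–Poisson–Landau system and related models, arXiv:2310.00777.

[12] P. Flynn, Z. Ouyang, B. Pausader, K. Widmayer, Scattering map for the Vlasov–Poisson system, *Peking Math. J.* 6 (2023).

[13] N. Guillen, L. Silvestre, The Landau equation does not blow up, *Acta Math.* 234 (2025); arXiv:2311.09420.

[14] Y. Guo, The Vlasov–Poisson–Boltzmann system near vacuum, *Comm. Math. Phys.* 218 (2001).

[15] Y. Guo, The Landau equation in a periodic box, *Comm. Math. Phys.* 231 (2002).

[16] Y. Guo, The Vlasov–Poisson–Landau system in a periodic box, *J. Amer. Math. Soc.* 25 (2012).

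[17] L.-B. He, W.-W. Li, Global stability and scattering theory for non-cutoff Boltzmann equation with soft potentials in the whole space: weak collision regime, arXiv:2309.01496.

[18] R. Illner, M. Shinbrot, The Boltzmann equation: global existence for a rare gas in an infinite vacuum, *Comm. Math. Phys.* 95 (1984).

[19] A. Ionescu, B. Pausader, X. Wang, K. Widmayer, On the asymptotic behavior of solutions to the Vlasov–Poisson system, *Int. Math. Res. Not.* (2022).

[20] J. W. Jang, J. Kim, Local existence and finite-time singularity formation in the Vlasov–Poisson–isotropic Landau system, arXiv:2603.14871.

[21] X. Li, Leafwise thermalization near vacuum for the inhomogeneous Landau equation with very soft and Coulomb potentials, arXiv:2611.18962.

[22] T.-P. Liu, T. Yang, S.-H. Yu, Energy method for Boltzmann equation, *Physica D* 188 (2004).

[23] J. Luk, Stability of vacuum for the Landau equation with moderately soft potentials, *Ann. PDE* 5 (2019).

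[24] S. Pankavich, Asymptotic dynamics of dispersive, collisionless plasmas, *Comm. Math. Phys.* 391 (2022).

[25] R. M. Strain, K. Zhu, The Vlasov–Poisson–Landau system in $\mathbb R^3_x$, *Arch. Ration. Mech. Anal.* 210 (2013).

[26] D. W. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

[27] W.-A. Yong, Singular perturbations of first-order hyperbolic systems with stiff source terms, *J. Differential Equations* 155 (1999).
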